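# Exponential Convergence of High Order Scott-Vogelius Discretizations of Incompressible Flow in Polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Scott-Vogelius elements on geometrically graded tetrahedral meshes approximate the velocity of stationary Stokes flow, and of every nonsingular stationary Navier-Stokes flow, with error $\mathcal O(\exp(-bN^{1/5}))$ in the number $N$ of unknowns. The domain is any Lipschitz polyhedron with no-slip walls, the force is analytic, and the Reynolds number is arbitrary. No bound on the discrete inf-sup constant is needed, and the iterated penalty method recovers the pressure at an exponential rate. The proof rests on two results. First, every weak solution of the stationary Navier-Stokes equations with such data is analytic in an anisotropically weighted sense. Second, fields with this regularity admit exponentially accurate approximation by continuous, pointwise divergence free piecewise polynomials on meshes of unbounded aspect ratio.

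## 1. Introduction

The strongest argument for high order finite elements is that, on suitably graded meshes, they converge exponentially even when the solution is singular at the boundary. For incompressible flow in polygons this is well understood. Solutions of the Stokes [14] and Navier-Stokes [15, 18] equations with analytic data lie in weighted analytic classes, and convergence theories are available for discontinuous Galerkin schemes [20] and for mass conserving conforming schemes [1].

The Scott-Vogelius elements [24] are the simplest conforming scheme with pointwise divergence free velocities, since they use only the standard continuous piecewise polynomials. Ainsworth and Parker [2] showed how to compute with them at high order by a statically condensed iterated penalty method. They also established uniform stability and optimal approximation in two dimensions, and listed the three dimensional counterparts as open. In three dimensions, stability with respect to the mesh size is known on barycentric refinements [27] and on Freudenthal meshes [10, 17, 28].

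These results concern shape regular meshes. A flow in a polyhedron, however, is singular along edges, and resolving it at an exponential rate calls for needle-shaped elements whose aspect ratios grow exponentially. The rate expected since the work of Babuška and Guo [4] is $\exp(-bN^{1/5})$. For linear second order problems it was proved on hexahedral meshes [21, 22], using the regularity theory of Costabel, Dauge and Nicaise [9]. Wihler and Wirz [25] treated a mixed discontinuous Galerkin method for linear elasticity, including the Stokes limit, on axis-parallel meshes.

Two obstacles separate these results from the Navier-Stokes equations and from divergence free elements. The first is regularity: weighted estimates of finite order are known in polyhedra [19], but the analytic theory [15, 18] is two dimensional. The second is stability: the usual route to divergence free approximation passes through the inf-sup constant, for which no uniform bound is available on such meshes. To our knowledge, no finite element method had been shown to converge exponentially for the Navier-Stokes equations in polyhedra. We remove both obstacles and obtain *exponential convergence of the Scott-Vogelius elements in every Lipschitz polyhedron, with no splitting of elements and no condition on singular vertices or edges of the mesh.*

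As in [9], the regularity proof treats derivatives along an edge separately from the others. We estimate them by the parameter trick [3], in the localized form of [11], which applies at every small scale because the nonlinearity is subcritical. Bernstein's principle of separate analyticity then supplies all mixed derivatives, so that these never have to be estimated in the nonlinear term.

For the approximation, we first modify the velocity so that it vanishes near the edges while remaining divergence free. Local polynomial approximations of the modified field are then joined by a version of the collating formula of Čech-de Rham theory [7], built on the $C^1$ element of Ženíšek [26]. Joining them loses a power of the smallest length scale, which exponential local accuracy absorbs.

Section 2 fixes notation and Section 3 states the results. Section 4 proves analytic regularity, and Section 5 constructs the divergence free approximation. The convergence of the discretization and of the iterated penalty method follows in Section 6. Appendix A constructs the meshes and the partition of unity.

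## 2. Mathematical Preliminaries

Let $\Omega\subset\mathbb R^3$ be a bounded, connected Lipschitz polyhedron with boundary $\Gamma$. Let $f$ be real analytic on $\bar\Omega$ and let $\mu\ge0$ be the Reynolds number. We consider
$$-\Delta u+\mu(u\cdot\nabla)u+\nabla q=f,\qquad \operatorname{div}u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Gamma. \tag{2.1}$$
Stokes flow is the case $\mu=0$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, $\|\cdot\|_1$ for the $H^1$ norm, and $V:=\{v\in H^1_0(\Omega)^3:\operatorname{div}v=0\}$.

Throughout, $(u,q)\in V\times L^2_0(\Omega)$ is any weak solution of (2.1). It is *nonsingular* if $z=0$ is the only $z\in V$ with
$$(\nabla z,\nabla v)+\mu((u\cdot\nabla)z+(z\cdot\nabla)u,v)=0\qquad\forall v\in V.$$
This holds automatically if $\mu$ is small. To approximate the pressure, we also use the weak solution $(w,\pi)\in H^1_0(\Omega)^3\times L^2_0(\Omega)$ of
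$$-\Delta w+\nabla\pi=0,\qquad\operatorname{div}w=q\quad\text{in }\Omega. \tag{2.2}$$

Constants $C,c>0$ may depend on $\Omega$, $f$, $\mu$, the solution, and the mesh parameter $\Lambda$ introduced below. They do not otherwise depend on the mesh, nor on any polynomial degree or order of differentiation.

### 2.1. Scott-Vogelius Discretization

Let $\mathcal T$ be a conforming partition of $\bar\Omega$ into closed tetrahedra, and set
$$X_D:=\{v\in H^1_0(\Omega)^3:v|_K\in\mathcal P_p(K)^3\ \ \forall K\in\mathcal T\},\qquad V_X:=X_D\cap V,\qquad N:=\dim X_D.$$
The Scott-Vogelius method uses the pair $X_D\times\operatorname{div}X_D$. Its velocity is characterized by
$$u_X\in V_X:\qquad(\nabla u_X,\nabla v)+\mu((u_X\cdot\nabla)u_X,v)=(f,v)\qquad\forall v\in V_X. \tag{2.3}$$
For a mesh vertex $a$, the patch $\omega_a$ is the union of the elements containing $a$.

### 2.2. Edges and Corners

Let $E$ be the union of the closed edges $e$ of $\Omega$, let $\tau_e$ be a unit tangent to $e$, and let $\mathcal C$ be the set of corners. Define
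$$r_e(x):=\operatorname{dist}(x,e),\qquad r(x):=\operatorname{dist}(x,E),\qquad R(x):=\operatorname{dist}(x,\mathcal C),$$
so that $r\le R$. At a point $x\notin E$, we measure vectors and derivatives by
$$|\xi|_x:=\frac{|\xi|}{R(x)}+\sum_e\frac{|\xi\times\tau_e|}{r_e(x)},\qquad [g]_{k,x}:=\sup_{|\xi_i|_x\le1}|D^kg(x)(\xi_1,\dots,\xi_k)|.$$
Note that $|\xi|/R(x)\le|\xi|_x\le C|\xi|/r(x)$. Near an edge, the unit ball of $|\cdot|_x$ is a needle of width about $r$ and length about $R$.

Since $\Omega$ is a cone near each corner, scaling and compactness give the following for every sufficiently small $\kappa>0$ and all $x\in\bar\Omega\setminus E$.

- **(P1)** In the ball $B(x,\kappa r(x))$, the domain $\Omega$ coincides with $\mathbb R^3$ or with a half-space.
- **(P2)** If $r_e(x)\le\kappa^2R(x)$, then in $B(x,\kappa R(x))$ the domain $\Omega$ coincides with an infinite wedge whose edge contains $e$. Moreover, $r_{e'}(x)\ge\kappa R(x)$ for all $e'\ne e$.

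In the situation of (P2) we call $x$ an *edge point*. At such a point, $r=r_e$ and $|\tau_e|_x\le C/R(x)$.

**Lemma 2.1.** *Let $x\notin E$.*

1. *If the segment $[x,y]$ avoids $E$ and $|y-x|_z\le\Lambda$ for all $z\in[x,y]$, then $r$, $R$ and the local norm at $x$ and at $y$ agree up to a factor $\mathrm e^\Lambda$. This hypothesis holds with $\Lambda=1$ whenever $|y-x|_x\le1/2$.*
2. *There is $c_0>0$ such that $[x,y]\subset\bar\Omega$ whenever $x,y\in\bar\Omega$ and $|y-x|_x\le c_0$.*

*Proof.* At any point off $e$, either $\nabla r_e\perp\tau_e$, or the nearest point of $e$ is a corner and $r_e\ge R$. Along $z=x+t\xi$, with $\xi=y-x$, the logarithmic derivatives of $R$ and of each $r_e$ are therefore bounded by $|\xi|_z$. So is that of $|\zeta|_z$, for any fixed $\zeta\neq0$, and integration gives the first claim. Taking $\zeta=\xi$ shows that $1/|\xi|_z$ is 1-Lipschitz in $t$. Hence if $|\xi|_x\le1/2$, then $|\xi|_z\le1$ and each $r_e$ stays bounded below for $t\le1$.

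If $x$ is not an edge point, part 2 follows from (P1), since $|\xi|\le c_0\kappa^{-2}r(x)$. At an edge point, the segment lies in the ball of (P2), and its projection across the edge has length at most $c_0r(x)$. For small $c_0$, the cross section of the wedge is convex within that distance of $x$. ∎

## 3. Exponential Convergence on Geometric Meshes

### 3.1. Regularity of the Flow

The first result requires neither small data nor nonsingularity.

**Theorem 3.1.** *The functions $u$, $q$, $w$ are smooth on $\bar\Omega\setminus E$. There is $\gamma\in(0,1)$, depending only on $\Omega$, such that with $W:=r^\gamma R^{-1/2}$,*
$$[u]_{k,x}+[w]_{k,x}+r(x)[q]_{k,x}\le C^{k+1}k!\,W(x)\qquad\forall k\ge0,\ x\in\bar\Omega\setminus E. \tag{3.1}$$

The proof is given in Section 4. A derivative across an edge thus costs a factor $1/r$, whereas a derivative along it costs only $1/R$. For $0<s<2$ we have
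$$\int_\Omega r^{s-2}R^{-1}\,dx\le\int_\Omega r^{s/2-2}R^{s/2-1}\,dx<\infty, \tag{3.2}$$
by cylindrical coordinates at the edges and spherical coordinates at the corners. Consequently, (3.1) places the solution in anisotropic weighted analytic classes of the kind used in [9].

### 3.2. Approximation of the Velocity

**Definition 3.2.** Let $\Lambda\ge1$ and $\varepsilon>0$. A conforming mesh is *$(\Lambda,\varepsilon)$-geometric* if each element $K$ is either *terminal*, meaning that $r\le\varepsilon$ on $K$, or *regular*, meaning that $K\cap E=\emptyset$ and
$$|y-z|_x\le\Lambda,\qquad|K|\ge r(x)^3/\Lambda\qquad\forall x,y,z\in K.$$

Such meshes exist with few elements, as shown in Appendix A.

**Lemma 3.3.** *There are $\Lambda$ and $C$, depending only on $\Omega$, such that for each $L\ge1$ there is a $(\Lambda,C2^{-L})$-geometric mesh $\mathcal T_L$ with at most $CL^2$ elements.*

The next result, proved in Section 5, takes the place of an inf-sup condition.

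**Theorem 3.4.** *For each $\Lambda$ there is $b>0$ with the following property. For every $(\Lambda,\varepsilon)$-geometric mesh and every $p\ge1$, there are $v_X\in V_X$ and $w_X\in X_D$ such that*
$$\|u-v_X\|_1+\|w-w_X\|_1\le C\eta,\qquad\eta:=\varepsilon^b+\mathrm e^{-bp}. \tag{3.3}$$

This leads to the main theorem.

**Theorem 3.5.** *Let $u$ be nonsingular and let $\Lambda\ge1$. There are $\varepsilon_0>0$, $p_0$, and a neighborhood of $u$ in $V$ such that, on every $(\Lambda,\varepsilon)$-geometric mesh with $\varepsilon\le\varepsilon_0$ and $p\ge p_0$, problem (2.3) has exactly one solution in that neighborhood. It satisfies $\|u-u_X\|_1\le C\eta$. In particular, there is $b'>0$ such that, for $\mathcal T=\mathcal T_L$ and $p=L$ sufficiently large,*
$$\|u-u_X\|_1\le C\exp(-b'N^{1/5}). \tag{3.4}$$
*If $\mu=0$, then $u_X$ is unique and no restriction on $\varepsilon$ or $p$ is needed.*

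### 3.3. The Iterated Penalty Method

Let $F(v):=(f,v)-\mu((u_X\cdot\nabla)u_X,v)$, let $\lambda\ge1$, and set $q^0:=0$. The iterated penalty method [13, 2] computes $u^n\in X_D$, for $n=0,1,\dots$, from
$$\begin{aligned}(\nabla u^n,\nabla v)+\lambda(\operatorname{div}u^n,\operatorname{div}v)&=F(v)+(q^n,\operatorname{div}v)\qquad\forall v\in X_D,\\ q^{n+1}&=q^n-\lambda\operatorname{div}u^n.\end{aligned} \tag{3.5}$$
For Stokes flow, $F$ does not involve $u_X$ and (3.5) is the usual solver. For $\mu>0$ it recovers the pressure from the computed velocity.

The analysis in [2] compares the iterates with the discrete solution and requires $\lambda\gtrsim\beta_X^{-2}$, where $\beta_X$ is the discrete inf-sup constant; see also [12]. A comparison with the exact solution avoids $\beta_X$.

**Theorem 3.6.** *Under the hypotheses of Theorem 3.5, for all $\lambda\ge1$ and $n\ge0$,*
$$\|u-u^n\|_1+\lambda^{-1/2}\|q-q^{n+1}\|\le C\big(\sqrt{n+1}\,\eta+\lambda^{-1}\big), \tag{3.6}$$
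*with $C$ independent of $\lambda$ and $n$. In particular, if $\eta\le1$ and $\lambda=\eta^{-\theta}$ with $0<\theta\le1$, then*
$$\|u-u^0\|_1\le C\eta^\theta,\qquad\|q-q^1\|\le C\eta^{\theta/2}.$$

On $\mathcal T_L$ with $p=L$, both errors decay exponentially in $N^{1/5}$. Theorems 3.5 and 3.6 are proved in Section 6. We make no claim about the limit of $q^n$ as $n\to\infty$ on a fixed mesh, and we do not track the dependence of the constants on $\mu$.

## 4. Analytic Regularity

We begin with a small gain of decay at the edges. The perturbation argument is familiar for scalar problems; see [5].

**Lemma 4.1.** *There is $\gamma_0\in(0,1/3)$, depending only on $\Omega$, such that $r^{-1-\gamma_0}u$, $r^{-1-\gamma_0}w$ and $r^{-\gamma_0}q$ are square integrable.*

*Proof.* Let $(z,s)\in H^1_0(\Omega)^3\times L^2(\Omega)$ satisfy $\operatorname{div}z=g$ and
$$(\nabla z,\nabla v)-(s,\operatorname{div}v)=(G_0,v)+(G_1,\nabla v)\qquad\forall v\in H_0^1(\Omega)^3,$$
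where $r^{-\gamma_0}(g,G_0,G_1)\in L^2$. For $0<t\le1$, put $\sigma:=(r+t)^{-\gamma_0}$, so that $|\nabla\sigma|\le\gamma_0\sigma/r$. The constants $s_t:=(\sigma,s)/(\sigma,1)$ are bounded uniformly in $t$. The functions $Z:=\sigma z$ and $S:=\sigma(s-s_t)\in L^2_0(\Omega)$ satisfy $\operatorname{div}Z=\sigma g+\nabla\sigma\cdot z$ and
$$\begin{aligned}(\nabla Z,\nabla v)-(S,\operatorname{div}v)={}&(G_0,\sigma v)+(G_1,\nabla(\sigma v))\\&+(z\otimes\nabla\sigma,\nabla v)-(\nabla z,v\otimes\nabla\sigma)+(s-s_t,\nabla\sigma\cdot v).\end{aligned}$$
Since $r\ge\operatorname{dist}(\cdot,\Gamma)$, Hardy's inequality gives $\|v/r\|\le C\|\nabla v\|$ on $H^1_0$, and hence also $\|\sigma\nabla z\|\le C\|\nabla Z\|$. Stability of the continuous Stokes problem yields
$$\|\nabla Z\|+\|S\|\le C\|r^{-\gamma_0}(g,G_0,G_1)\|+C\gamma_0(\|\nabla Z\|+\|S\|),$$
with $C$ depending only on $\Omega$. Choose $\gamma_0$ so that the last term can be absorbed, and let $t\to0$. Hardy's inequality and Fatou's lemma show that $r^{-1-\gamma_0}z$ and $r^{-\gamma_0}s$ belong to $L^2$.

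Apply this first to $(u,q)$, with $G_0=f$ and $G_1=\mu u\otimes u$. The hypothesis holds because $u\in L^6$ and $r^{-\gamma_0}\in L^6$. Then apply it to $(w,\pi)$, with $g=q$. ∎

### 4.1. Local Estimates

Let $\mathcal K$ be $\mathbb R^3$, a half-space with the origin on its boundary, or one of the wedges in (P2) with the origin on its edge. Let $Y$ be the space of translations preserving $\mathcal K$, and write $\partial_Y^\alpha$ for derivatives in orthonormal coordinates on $Y$. Set $D_s:=\mathcal K\cap B(0,s)$.

**Lemma 4.2.** *There are $\mu_0>0$ and $C$, depending only on $\mathcal K$, with the following property. Suppose that:*

- *$u,w\in H^1(D_2)^3$ and $q,\pi\in L^2(D_2)$ have norms at most one;*
- *they satisfy the differential equations in (2.1) and (2.2) on $D_2$, with $\mu\le\mu_0$;*
- *$u=w=0$ on $\partial\mathcal K\cap B(0,2)$;*
- *$f$ is holomorphic and bounded by one on the ball of radius 3 in $\mathbb C^3$.*

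*Then $U:=(u,\nabla u,q,w,\nabla w,\pi)$ satisfies*
$$\|\partial_Y^\alpha U\|_{L^2(D_1)}\le C^{|\alpha|+1}|\alpha|!\qquad\forall\alpha. \tag{4.1}$$
*If $\mathcal K$ is $\mathbb R^3$ or a half-space, then $U$ is smooth on $\bar D_{1/2}$, and all its derivatives satisfy*
$$|\partial^\alpha U|\le C^{|\alpha|+1}|\alpha|!\qquad\text{on }\bar D_{1/2}. \tag{4.2}$$

*Proof.* **Step 1: derivatives along $Y$.** Fix $\chi\in C_c^\infty(B(0,2))$ with $\chi=1$ on $B(0,3/2)$. For small $t\in Y$, the map $\Phi_t(x):=x+\chi(x)t$ is a diffeomorphism of $D_2$. It preserves $\partial\mathcal K$ and is the identity near the sphere $|x|=2$. Write $u_t:=u\circ\Phi_t$, and similarly for the other unknowns. Then
$$z(t):=(u_t-u,\ q_t-q,\ w_t-w,\ \pi_t-\pi)$$
belongs to $\mathcal H:=(H^1_0(D_2)^3\times L^2(D_2))^2$ and tends to zero as $t\to0$.

Put $J_t:=\det D\Phi_t$, $\nabla_tv:=(\nabla v)(D\Phi_t)^{-1}$ and $\operatorname{div}_t:=\operatorname{tr}\nabla_t$. A change of variables gives, for all $v\in H^1_0(D_2)^3$,
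$$(J_t\nabla_tu_t,\nabla_tv)+\mu(J_t(\nabla_tu_t)u_t,v)-(J_tq_t,\operatorname{div}_tv)=(J_t\,f\circ\Phi_t,v),$$
$$(J_t\nabla_tw_t,\nabla_tv)-(J_t\pi_t,\operatorname{div}_tv)=0,$$
together with
$$\operatorname{div}_tu_t=0,\qquad\operatorname{div}_tw_t=q_t,\qquad(J_t,q_t)=(1,q),\qquad(J_t,\pi_t)=(1,\pi).$$

Impose the two divergence equations only modulo constants, and extend all pairings bilinearly to complex functions. The system then makes sense for small $t\in Y+\mathrm iY$, and it has the form
$$\mathcal Sz+\mathcal R(t,z)=0.$$
Here $\mathcal S$ is the part linear in $z$ at $t=0$, $\mu=0$. It is block triangular, with the Stokes operator in both diagonal blocks, and so is an isomorphism from $\mathcal H$ onto $(H^{-1}(D_2)^3\times(L^2(D_2)/\mathbb C)\times\mathbb C)^2$. The remainder $\mathcal R$ is holomorphic. Since $H^1\subset L^4$,
$$\|\mathcal R(t,0)\|\le C|t|,\qquad\|\partial_z\mathcal R(t,z)\|\le C(|t|+\mu)\quad\text{for }\|z\|_{\mathcal H}\le1.$$

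For suitable $t_0$ and $\mu_0$, the map $-\mathcal S^{-1}\mathcal R(t,\cdot)$ is thus a uniform contraction of the unit ball for $|t|<t_0$. Its fixed point is holomorphic in $t$, and by uniqueness it equals $z(t)$ for small real $t$. On $D_1$ we have $u_t=u(\cdot+t)$, and likewise for the other unknowns. The $t$-derivatives at zero are therefore the distributional derivatives along $Y$, and Cauchy's estimates give (4.1). If $\mathcal K=\mathbb R^3$, then (4.2) follows by Sobolev embedding.

**Step 2: normal derivatives.** Let $\mathcal K=\{x_3>0\}$ and $\Delta':=\partial_1^2+\partial_2^2$. The equations give
$$\begin{aligned}\partial_3^2u_3&=-\partial_1\partial_3u_1-\partial_2\partial_3u_2,\\ \partial_3^2u_i&=-\Delta'u_i+\partial_iq+\mu u\cdot\nabla u_i-f_i\qquad(i=1,2),\\ \partial_3q&=\Delta'u_3+\partial_3^2u_3-\mu u\cdot\nabla u_3+f_3.\end{aligned}$$
The same relations hold for $(w,\pi)$, with $\mu=0$, $f=0$, and $\partial_3q$ added to the right side of the first. Substituting successively, we obtain a first order system
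$$\partial_3U=A_1\partial_1U+A_2\partial_2U+A_3U+A_4\big(\mu(u\cdot\nabla)u-f\big) \tag{4.3}$$
with constant matrices $A_i$.

On the box $B:=(-\frac12,\frac12)^2\times(0,\frac12)\subset D_1$, we have the embedding
$$\|g\|_{L^\infty(B)}\le C\sum_{|\beta|\le2}\big(\|\partial_Y^\beta g\|_{L^2(B)}+\|\partial_3\partial_Y^\beta g\|_{L^2(B)}\big).$$
With (4.1), it bounds $\partial_Y^\alpha u$ in $L^\infty(B)$ by $C^{|\alpha|+1}|\alpha|!$. Leibniz' rule and (4.3) then give a bound of this form for $\partial_3\partial_Y^\alpha U$ in $L^2(B)$, and hence for $\partial_Y^\alpha U$ in $L^\infty(B)$. Repeated use of (4.3) shows that $U\in C^\infty(\bar B)$.

At any $y\in\bar B$, the Taylor series of $U$ is the formal solution of (4.3) whose Cauchy data on $x_3=y_3$ are the Taylor series of $U(\cdot,\cdot,y_3)$. These data and $f$ have convergent majorants independent of $y$ and of the solution. The majorant proof of the Cauchy-Kovalevskaya theorem now gives (4.2). ∎

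The next lemma converts bounds on pure derivatives into bounds on all derivatives. It also transfers smallness of a function to its derivatives.

**Lemma 4.3.** *Let $\hat Q=(-1,1)^3$ and $A\ge1$. Suppose that $\|g\|_{L^2(\hat Q)}\le m$ and $\|\partial_i^kg\|_{L^2(\hat Q)}\le MA^kk!$ for all $k\ge0$ and $i=1,2,3$. Then, for $0<\theta\le1$,*
$$\|\partial^\alpha g\|_{L^\infty(\hat Q)}\le C(A,\theta)^{|\alpha|+1}|\alpha|!\,m^{1-\theta}M^\theta\qquad\forall\alpha.$$

*Proof.* Let $g_\nu$ be the coefficients of $g$ in the orthonormal tensor product Legendre basis. Orthogonality of the $k$th derivatives of the Legendre polynomials with weight $(1-s^2)^k$ gives the standard bound [23]
$$|g_\nu|^2\le\frac{(\nu_i-k)!}{(\nu_i+k)!}\,\|\partial_i^kg\|_{L^2(\hat Q)}^2\qquad(k\le\nu_i).$$
Hence $|g_\nu|\le M(2Ak/\nu_i)^k$ for $1\le k\le\nu_i/2$. Taking the largest $\nu_i$ and $k=\lfloor\nu_i/(2\mathrm eA)\rfloor$ yields $|g_\nu|\le CM\mathrm e^{-c|\nu|}$. Since also $|g_\nu|\le m$,
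$$|g_\nu|\le Cm^{1-\theta}M^\theta\mathrm e^{-c\theta|\nu|}.$$
The Legendre polynomial of degree $j$ is bounded by $\varrho^j$ on the Bernstein ellipse with parameter $\varrho>1$. The series therefore converges on a fixed complex neighborhood of the closed cube, with sum bounded by $Cm^{1-\theta}M^\theta$. Cauchy's estimates finish the proof. ∎

### 4.2. Proof of Theorem 3.1

Suppose that $\Omega$ coincides with $x_0+\mathcal K$ in $B(x_0,2\rho)$. Substitute $x=x_0+\rho y$, multiply $u$ and $w$ by $\rho^{1/2}/M_0$, and multiply $q$ and $\pi$ by $\rho^{3/2}/M_0$. Apart from the factor $1/M_0$, this preserves the $L^6$ norms of the velocities and the $L^2$ norms of their gradients and of the pressures. The new Reynolds number is $\mu M_0\rho^{1/2}$, and the new force is $\rho^{5/2}f/M_0$.

Thus, for a fixed large $M_0$, Lemma 4.2 applies whenever $\rho$ is below a fixed threshold. We take $\kappa\le1/16$ so small that all radii below have this property.

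Given $y\in\bar\Omega\setminus E$, let $\rho=\kappa r(y)/4$. If $\operatorname{dist}(y,\Gamma)\le\rho/2$, apply (4.2) about the nearest boundary point, using (P1). Otherwise apply it about $y$, with $\rho/4$ in place of $\rho$. In either case
$$|\partial^\alpha(u,w,q)(y)|\le C^{|\alpha|+1}|\alpha|!\,r(y)^{-3/2-|\alpha|}. \tag{4.4}$$

Now fix $x\in\bar\Omega\setminus E$ and write $r=r(x)$, $R=R(x)$. By (P1), for small $c$ there is a cube $Q\subset\bar\Omega$ of side $cr$ with a vertex at $x$. If $x$ is an edge point, we take its third side parallel to $e$ and extend that side to length $cR$, as (P2) allows. In both cases $|Q|\simeq r^2R$, and $r(\cdot)\simeq r$ on $Q$ by Lemma 2.1.

At an edge point, we also apply (4.1) about the nearest point $x_0\in e$, with $\rho=\kappa R/4$. Since $Q\subset B(x_0,\rho)$ for small $c$,
$$R^k\|\partial_{\tau_e}^k(u,w,q)\|_{L^2(Q)}\le C^{k+1}k!. \tag{4.5}$$

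Let $g$ be a component of $u$, $w$ or $r(x)q$, transported affinely from $Q$ to $\hat Q$. By (4.4), (4.5) and Lemma 4.1, the hypotheses of Lemma 4.3 hold with $A=C$ and
$$M=Cr^{-3/2},\qquad m=C|Q|^{-1/2}r^{1+\gamma_0}\le Cr^{\gamma_0}R^{-1/2}.$$
Let $\gamma:=\gamma_0/2$. For a small fixed $\theta$ we have $m^{1-\theta}M^\theta\le Cr^\gamma R^{-1/2}$. Vectors with $|\xi|_x\le1$ have bounded length in the coordinates of $\hat Q$, so (3.1) follows. ∎

## 5. Divergence Free Approximation

### 5.1. Truncation Near the Edges

A cutoff cannot be analytic, but it can obey analytic bounds up to any prescribed order. For each $n\ge1$ there is an Ehrenpreis cutoff [16, §1.4], that is, a function $\chi\in C^\infty(\mathbb R^3)$ with
$$\chi(y)=0\ \ (|y|\le1),\qquad\chi(y)=1\ \ (|y|\ge2),\qquad|D^k\chi|\le(Cn)^k\ \ (k\le n+3).$$

**Lemma 5.1.** *There is $\delta_0\in(0,1/2)$ such that, for $0<\delta\le\delta_0$ and $n\ge1$, there are $\tilde u,\tilde w\in C^\infty(\bar\Omega)^3$ that vanish on $\Gamma$ and on $\{r\le\delta\}$, with $\operatorname{div}\tilde u=0$ and*
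$$\|u-\tilde u\|_1+\|w-\tilde w\|_1\le Cn^3\delta^{\gamma/2}, \tag{5.1}$$
$$[\tilde u]_{k,x}+[\tilde w]_{k,x}\le Cn^2\delta^{-1/2}(Cn)^k\qquad(k\le n+2,\ x\in\bar\Omega\setminus E). \tag{5.2}$$

*Proof.* Put $\delta_1:=6\delta/\kappa^2$. We truncate first at the corners and then at the edges, on the following subsets $O$ of $\bar\Omega\setminus E$.

- At a corner, taken as the origin, let $\Pi:=I$, $h:=\delta_1$ and $O:=\{|x|<3h\}$.
- At an edge $e$, with the origin on $e$, let $\Pi:=I-\tau_e\tau_e^T$, $h:=\delta$ and $O:=\{r_e<3h,\ R>\delta_1/2\}$.

For small $\delta_0$, the corner regions are disjoint and $\Omega$ is a cone in each. The edge regions consist of edge points and are disjoint by (P2).

Let $A_t:=I-(1-t)\Pi$ for $0<t\le1$. For $x\in O$, the point $A_tx$ lies in $\bar\Omega\setminus E$, and it lies on $\Gamma$ exactly when $x$ does. Moreover,
$$|A_t\xi|_{A_tx}\le C|\xi|_x,\qquad W(A_tx)\le Ct^{-1/2}W(x),\qquad|\Pi\xi|\le3h|\xi|_x. \tag{5.3}$$
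Indeed, at a corner, $A_t$ multiplies $R$ and the distances to the incident edges by $t$, while the other edges remain at distance at least $c$. At an edge, $A_t$ multiplies $r_e$ and $\xi\times\tau_e$ by $t$, changes $R$ by a bounded factor, and keeps the other edges at distance at least $cR$.

Suppose that $v$ is smooth on $\bar\Omega\setminus E$, is divergence free, vanishes on $\Gamma\setminus E$, and satisfies
$$[v]_{k,x}\le M(Cn)^kW(x)\qquad(k\le n+2). \tag{5.4}$$
On $O$, define
$$\psi(x):=\int_0^1A_t\big(v(A_tx)\times\Pi x\big)\,dt.$$
By (5.3) and Leibniz' rule, $[\psi]_{k,x}\le CMh(Cn)^kW(x)$ for $k\le n+2$. Also $\psi=0$ on $\Gamma$. The homotopy formula for the closed 2-form associated with $v$ reads
$$\frac{d}{dt}\Big(\det(A_t)A_t^{-1}v(A_tx)\Big)=\operatorname{curl}\Big(A_t\big(v(A_tx)\times\Pi x\big)\Big).$$
The expression differentiated on the left is $\mathcal O(t^{1/2}W(x))$ as $t\to0$. Hence $\operatorname{curl}\psi=v$.

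With $\chi_h(x):=\chi(\Pi x/h)$, replace $v$ on $O$ by
$$\operatorname{curl}(\chi_h\psi)=\chi_hv+\nabla\chi_h\times\psi.$$
This field is divergence free and vanishes on $\Gamma$. It vanishes where $|\Pi x|\le h$ and equals $v$ where $|\Pi x|\ge2h$. By the last inequality in (5.3), it satisfies (5.4) with $CnM$ in place of $M$ and a larger $C$.

Theorem 3.1 gives (5.4) for $v=u$, with $M=C$. After the corner step, the field vanishes where $R\le\delta_1$. In the edge step, both $v$ and $\psi$ therefore vanish on the part of $O$ where $R<3\delta_1/4$, so the modified field joins smoothly to $v$. Derivatives of order $k>n+2$ remain bounded by finite multiples of $W$ in both steps, which justifies smoothness of every order.

The result $\tilde u$ vanishes where $r\le\delta$, equals $u$ where $r\ge2\delta_1$, and satisfies (5.4) with $M=Cn^2$. This proves (5.2) for $\tilde u$. Using the case $k=1$ and (3.2),
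$$\|\nabla(u-\tilde u)\|^2\le Cn^6\int_{\{r\le2\delta_1\}}r^{2\gamma-2}R^{-1}\,dx\le Cn^6\delta^\gamma.$$
The field $\tilde w$ is obtained by multiplying $w$ by the same cutoffs, without the terms containing $\psi$. It obeys the same estimates. ∎

### 5.2. Approximation on Vertex Patches

We say that $g$ vanishes to order 1 on a set if $g=0$ there, and to order 2 if $\nabla g=0$ there as well. Order 0 imposes no condition.

**Lemma 5.2.** *Let $a$ be a vertex such that all elements of $\omega_a$ are regular. Let $g\in C^\infty(\bar\Omega)$ satisfy $[g]_{k,x}\le M(An)^k$ for $k\le n+2$ and $x\in\bar\Omega\setminus E$. Let $j\in\{0,1,2\}$. If $j>0$, suppose that $a$ lies on a face $F$ of $\Omega$ on which $g$ vanishes to order $j$. Then there is a polynomial $P$ of degree at most $Cn$, vanishing to order $j$ on the plane of $F$, such that*
$$\|g-P\|_{L^\infty(\omega_a)}\le CMn^22^{-n}.$$
*Here $C$ also depends on $A$.*

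*Proof.* Choose affine coordinates $y$, centered at $a$, in which the Euclidean norm is uniformly equivalent to $|\cdot|_a$. If $j>0$, rotate them so that $F\subset\{y_3=0\}$. All distances in this proof refer to these coordinates. The patch lies in a cube $[-H,H]^3$ with $H\le C$.

By Lemma 2.1, there is a fixed $\vartheta>0$ with three properties. The $3\vartheta$-neighborhood of $\omega_a$ avoids $E$. The local norms there are uniformly equivalent to the Euclidean norm. Any two of its points that lie in $\bar\Omega$ and are at most $\vartheta$ apart are joined by a segment in $\bar\Omega$.

Let $g_0:=g/y_3^j$ on $O:=\{y\in\bar\Omega:\operatorname{dist}(y,\omega_a)<\vartheta\}$. We claim that $g_0$ is smooth there and
$$|D^kg_0|\le M'(Cn)^k\quad\text{on }O\qquad(k\le n),\qquad M':=CMn^2. \tag{5.5}$$
This is immediate if $j=0$, and it follows from Leibniz' rule where $|y_3|>\vartheta/2$. Suppose that $j>0$, $y\in O$ and $|y_3|<\vartheta$. Choose $y^*\in\omega_a$ within distance $\vartheta$ of $y$, and put $y':=(y_1,y_2,0)$. The segment $[0,y']$ lies within $2\vartheta$ of $[0,y^*]\subset\omega_a$, so it avoids $E$ and remains in $F$. Thus $y'\in F$ and $[y',y]\subset\bar\Omega$. Taylor's formula gives
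$$g_0(y)=\int_0^1(1-t)^{j-1}\,\partial_3^jg(y_1,y_2,ty_3)\,dt,$$
which proves (5.5).

For $z\in\omega_a$, let $T_z$ be the Taylor polynomial of $g_0$ at $z$ of degree $n-1$. By (5.5), $|T_z|\le M'\mathrm e^{Cn}$ on the cube. For a sufficiently small fixed $s<\vartheta/2$,
$$|g_0(y)-T_z(y)|\le M'\frac{(2Cns)^n}{n!}\le M'2^{-n}\qquad\text{if }y\in\omega_a,\ |y-z|\le2s. \tag{5.6}$$

Let $B_\nu$ be the tensor product Bernstein polynomials of degree $m$ on the cube, with nodes $y_\nu$. Let $z_\nu$ be a point of $\omega_a$ nearest to $y_\nu$, and set
$$P_0:=\sum_\nu B_\nu T_{z_\nu}.$$
Fix $y\in\omega_a$. The weights $B_\nu(y)$ are nonnegative and sum to one. If $|y_\nu-y|\le s$, then $|z_\nu-y|\le2s$ and (5.6) applies. By Hoeffding's inequality for the binomial distribution, the remaining weights sum to at most $6\mathrm e^{-cm}$. Hence
$$|g_0(y)-P_0(y)|\le M'\big(2^{-n}+C\mathrm e^{Cn-cm}\big).$$
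Take $m$ to be a sufficiently large fixed multiple of $n$, and let $P:=y_3^jP_0$. ∎

### 5.3. Joining the Local Approximations

We use the following partition of unity, constructed in Appendix A.

**Lemma 5.3.** *On any conforming mesh there are piecewise polynomials $\varphi_a\in C^1(\bar\Omega)$ of degree 9, indexed by the vertices, with $\sum_a\varphi_a=1$. Each $\varphi_a$ vanishes to order 2 on every element and every mesh triangle not containing $a$. Moreover, $\|\varphi_a\|_{C^2(K)}\le C|K|^{-s}$ for an absolute constant $s$.*

**Lemma 5.4.** *Let $v\in C^\infty(\bar\Omega)^3\cap V$. For each vertex $a$, let $P_a$ be a polynomial vector field of degree at most $p-18$, and put $d_a:=v-P_a$. Suppose that, on every boundary triangle containing $a$, the field $d_a$ vanishes and its normal component vanishes to order 2. Then there is $v_X\in V_X$ with*
$$\|v-v_X\|_{C^1(K)}\le C|K|^{-2s}\max_{a\in K}\|d_a\|_{C^2(K)}\qquad\forall K\in\mathcal T. \tag{5.7}$$

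*Proof.* Let $a,a'$ be vertices of an element $K$, with midpoint $m$. For $x\in K$, define
$$\psi_a(x):=\int_0^1t\,d_a(a+t(x-a))\times(x-a)\,dt,$$
$$g_{aa'}(x):=\int_0^1(\psi_{a'}-\psi_a)(m+t(x-m))\cdot(x-m)\,dt.$$
Summing over the vertices of $K$, let
$$\Psi[d]:=\sum_a\varphi_a\psi_a+\sum_{a,a'}\varphi_ag_{aa'}\nabla\varphi_{a'},\qquad v_X|_K:=v-\operatorname{curl}\Psi[d].$$
The field $v_X$ is divergence free on each element, and
$$\operatorname{curl}\Psi[d]=\sum_a\big(\varphi_a\operatorname{curl}\psi_a+\nabla\varphi_a\times\psi_a\big)+\sum_{a,a'}\big(g_{aa'}\nabla\varphi_a+\varphi_a\nabla g_{aa'}\big)\times\nabla\varphi_{a'}. \tag{5.8}$$
This formula and Lemma 5.3 give (5.7). It remains to check that $v_X\in X_D$.

*Continuity.* On a mesh triangle $T$, only the terms of (5.8) with $a,a'\in T$ survive. For these terms and $x\in T$, all segments of integration lie in $T$. The values and first derivatives of $\psi_a$ and $g_{aa'}$ at $x$ are then determined by those of the globally smooth fields $d_a,d_{a'}$ on $T$. Since $\varphi_a\in C^1$, both elements sharing $T$ give the same value in (5.8).

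*Boundary values.* Let $T\subset\Gamma$ lie in the plane $x_3=0$, and let $a,a'\in T$. The tangential components of $d_a$ and the normal component of $x-a$ vanish to order 1 on $T$, and the normal component of $d_a$ vanishes to order 2. Hence the tangential components of $\psi_a$ vanish to order 2 and its normal component to order 1. It follows that $\psi_a=\operatorname{curl}\psi_a=0$ on $T$, and that $g_{aa'}$ vanishes to order 2. Thus (5.8) vanishes on $T$.

*Polynomial degree.* By linearity, $\Psi[d]=\Psi[v]-\Psi[P]$, where $\Psi[v]$ is formed with $v$ at every vertex. On $K$, the field $\operatorname{curl}\Psi[P]$ is a polynomial of degree at most $p$.

For $\Psi[v]$, the Poincaré lemma on $K$ gives $\operatorname{curl}\psi_a=v$ and $\nabla g_{aa'}=\psi_{a'}-\psi_a$. Fix a vertex $o$ of $K$. Then $\psi_a=\psi_o+\nabla g_{oa}$ and $g_{aa'}=g_{oa'}-g_{oa}+c_{aa'}$, with constants $c_{aa'}$. Since $\sum_a\varphi_a=1$,
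$$\Psi[v]=\psi_o+\nabla\Big(\sum_a\varphi_ag_{oa}\Big)+\sum_{a,a'}c_{aa'}\varphi_a\nabla\varphi_{a'}.$$
Consequently,
$$v_X|_K=\operatorname{curl}\Psi[P]-\sum_{a,a'}c_{aa'}\nabla\varphi_a\times\nabla\varphi_{a'}\in\mathcal P_p(K)^3.\qquad∎$$

### 5.4. Proof of Theorem 3.4

Let $\mathrm e^\Lambda\varepsilon\le\delta\le\delta_0$ and $n\ge1$, and take $\tilde u,\tilde w$ from Lemma 5.1. Call a vertex $a$ *active* if $\omega_a$ contains a point with $r>\delta$. For the other vertices, $\tilde u$ vanishes on $\omega_a$ and we set $P_a:=0$.

Let $a$ be active. An element of $\omega_a$ containing a point with $r>\delta$ is regular, so Lemma 2.1 gives $r(a)>\mathrm e^{-\Lambda}\delta\ge\varepsilon$. Hence every $K\subset\omega_a$ is regular and satisfies $|K|\ge c\delta^3$.

Apply Lemma 5.2 to the components of $\tilde u$. If $a\in\Omega$, take $j=0$. If $a\in\Gamma$, take $j=1$ for the tangential components and $j=2$ for the normal component. The latter choice is allowed because $\tilde u$ is divergence free and vanishes on $\Gamma$. We obtain $P_a$, of degree at most $Cn$, such that $d_a=\tilde u-P_a$ satisfies the boundary conditions of Lemma 5.4 and
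$$\|d_a\|_{L^\infty(\omega_a)}\le Cn^4\delta^{-1/2}2^{-n}.$$

In the rest of the proof, $s$ denotes a fixed exponent that may increase from line to line. For $K\subset\omega_a$, the affine maps between $K$ and a reference tetrahedron have norms at most $C\delta^{-3}$. By (5.2), and by Markov's inequality applied to $P_a$, we have $\|d_a\|_{C^3(K)}\le C(n/\delta)^s$. The interpolation inequality $\|g\|_{C^2}\le C\|g\|_{C^0}^{1/3}\|g\|_{C^3}^{2/3}$ on the reference tetrahedron then gives
$$\|d_a\|_{C^2(K)}\le C(n/\delta)^s2^{-n/3}.$$

Provided that $p\ge Cn$, Lemma 5.4 yields $v_X\in V_X$. The right side of (5.7) is zero on elements without an active vertex. For $\tilde w$, use Lemma 5.2 with $j=1$ for all components at boundary vertices, and let $w_X\in X_D$ be the sum of the resulting polynomials multiplied by $\varphi_a$. Together with (5.1),
$$\|u-v_X\|_1+\|w-w_X\|_1\le Cn^3\delta^{\gamma/2}+C(n/\delta)^s2^{-n/3}.$$

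Choose $n=\lceil C_1\log(1/\delta)\rceil$ with $C_1$ large. The right side is then at most $C\delta^{\gamma/4}$, and the degree condition holds if $p\ge C_2\log(1/\delta)$. Finally, set
$$\delta:=\max\{\mathrm e^\Lambda\varepsilon,\ \mathrm e^{-p/C_2}\}.$$
If $\delta\le\delta_0$, this proves (3.3). Otherwise $\eta$ is bounded below, and $v_X=w_X=0$ suffices. ∎

## 6. Convergence of the Discretization and the Iterated Penalty Method

### 6.1. Proof of Theorem 3.5

We follow the argument of Brezzi, Rappaz and Raviart [8]. Equip $V$ with the inner product $(\nabla\cdot,\nabla\cdot)$, and let $\Pi_X$ be the orthogonal projection onto $V_X$. If $\mu=0$, then $u_X=\Pi_Xu$, and Theorem 3.4 gives the error bound.

Stokes velocities with polynomial forces are dense in $V$, since an element of $V$ orthogonal to all of them is $L^2$-orthogonal to all polynomial fields. Theorem 3.4 applies to each such velocity. Hence $\Pi_X\to I$ strongly along any sequence of $(\Lambda,\varepsilon)$-geometric meshes with $\varepsilon\to0$ and $p\to\infty$.

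Define $\mathcal N:V\to V$ by
$$(\nabla\mathcal N(z),\nabla v)=(f,v)-\mu((z\cdot\nabla)z,v)\qquad\forall v\in V.$$
Then $u=\mathcal N(u)$, and (2.3) reads $u_X=\Pi_X\mathcal N(u_X)$. Write $\mathcal N(u+z)=u+\mathcal Az+\mathcal Q(z)$, with $\mathcal A$ linear and $\mathcal Q$ a bounded quadratic map.

The operator $\mathcal A$ is compact, because it factors through the compact embedding $L^{3/2}\subset H^{-1}$. Nonsingularity therefore makes $I-\mathcal A$ invertible, and $\Pi_X\mathcal A\to\mathcal A$ in norm. Thus $\mathcal B:=I-\Pi_X\mathcal A$ has a uniformly bounded inverse for $\varepsilon\le\varepsilon_0$ and $p\ge p_0$. For $z=u_X-u$, problem (2.3) becomes
$$z=\mathcal B^{-1}\big(\Pi_Xu-u+\Pi_X\mathcal Q(z)\big).$$
After adjusting $\varepsilon_0$ and $p_0$, the right side is a contraction of a fixed small ball, with contraction factor $1/2$. Its fixed point satisfies $\|z\|_1\le C\|u-\Pi_Xu\|_1\le C\eta$.

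On $\mathcal T_L$ with $p=L$, we have $N\le CL^5$ and $\eta\le C\mathrm e^{-cL}$. This gives (3.4). ∎

### 6.2. Proof of Theorem 3.6

Take $v_X$ and $w_X$ from Theorem 3.4. By (2.1) and Theorem 3.5,
$$F(v)=(\nabla v_X,\nabla v)-(q,\operatorname{div}v)+\ell(v),\qquad|\ell(v)|\le C\eta\|\nabla v\|.$$
With $z^n:=u^n-v_X$ and $s^n:=q^n-q$, the iteration (3.5) becomes
$$(\nabla z^n,\nabla v)-(s^{n+1},\operatorname{div}v)=\ell(v)\quad\forall v\in X_D,\qquad\lambda\operatorname{div}z^n=s^n-s^{n+1}. \tag{6.1}$$

For $n=0$, take $v=z^0+\lambda^{-1}w_X$. Then $\lambda\operatorname{div}v=\zeta-s^1$, where $\zeta:=\operatorname{div}w_X-q$ satisfies $\|\zeta\|\le C\eta$ by (2.2). Hence
$$\|\nabla v\|^2+\lambda^{-1}\|s^1\|^2=\ell(v)+\lambda^{-1}(\nabla w_X,\nabla v)+\lambda^{-1}(s^1,\zeta).$$
Since $\|w_X\|_1\le C(1+\eta)$ and $\lambda\ge1$, Young's inequality gives
$$\|\nabla z^0\|^2+\lambda^{-1}\|s^1\|^2\le C(\eta^2+\lambda^{-2}).$$

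For $n\ge1$, take $v=z^n$ in (6.1). Young's inequality now gives
$$\|\nabla z^n\|^2+\lambda^{-1}\|s^{n+1}\|^2\le\lambda^{-1}\|s^n\|^2+C\eta^2.$$
Induction on $n$ and (3.3) prove (3.6). ∎

## Appendix A. Meshes and Partitions of Unity

### A.1. Proof of Lemma 3.3

Triangulate $\bar\Omega$ so that $\mathcal C$ and $E$ are subcomplexes, and let $\mathcal T_0$ be the full barycentric subdivision. Each $K_0\in\mathcal T_0$ contains at most one corner, and it meets $E$ in the empty set, one vertex, or one edge. Using the hat functions $\lambda_a$ of $\mathcal T_0$, define
$$s_{\mathcal C}:=\sum_{a\notin\mathcal C}\lambda_a,\qquad s_E:=\sum_{a\notin E}\lambda_a.$$
Then $s_E\le s_{\mathcal C}$, $s_{\mathcal C}\simeq R$ and $s_E\simeq r$.

Let $I_j:=[2^{-j-1},2^{-j}]$ for $0\le j<L$, and let $I_L:=[0,2^{-L}]$. The sets
$$K_0\cap\{s_{\mathcal C}\in I_i\}\cap\{s_E\in I_j\}$$
with nonempty interior have $i\le j$. They form a face-to-face partition into $\mathcal O(L^2)$ convex polytopes, each with at most eight facets. Order all their vertices. Proceeding by increasing dimension, triangulate each face and cell by coning from its first vertex. This gives a conforming mesh $\mathcal T_L$ with $\mathcal O(L^2)$ elements and no additional vertices.

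Elements with $j=L$ are terminal for $\varepsilon=C2^{-L}$. Let $K\subset K_0$ be an element with $j<L$. Then $K\cap E=\emptyset$, and $r\simeq2^{-j}$ and $R\simeq2^{-i}$ on $K$. Let $x,y,z\in K$. If $K_0\cap E=\emptyset$, then clearly $|y-z|_x\le C$. Otherwise, choose a vertex $a_0\in K_0\cap E$, taking the corner if there is one, and write
$$y-z=\sum_{a\ne a_0}(\lambda_a(y)-\lambda_a(z))(a-a_0).$$

Terms with $a\notin E$ have length $\mathcal O(r)$, and so have bounded local norm. There is at most one further term. It is parallel to an edge $e$ and has length $\mathcal O(R)$. In that case $r_e\le Cs_E\le Cr_{e'}$ on $K_0$ for every $e'\ne e$, so (P2) implies $r_{e'}\ge cR$. This term therefore has bounded local norm too.

Finally, the cell is defined by $\lambda_a\ge0$ and by bounds on sums of the $\lambda_a$ over nested sets of indices. This system is totally unimodular, and its bounds are multiples of $2^{-j-1}$. The barycentric coordinates of the vertices of $K$ are thus multiples of $2^{-j-1}$, and $|K|\ge2^{-3(j+1)}|K_0|\ge cr^3$. Hence $K$ is regular. ∎

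### A.2. Proof of Lemma 5.3

We use the element of Ženíšek [26], written in terms of moments. Its $220=\dim\mathcal P_9$ degrees of freedom are:

- at each vertex, the derivatives of order at most 4;
- on each edge, the moments of the first normal derivatives against $\mathcal P_0$ and of the second normal derivatives against $\mathcal P_1$;
- on each triangle, the moment of the function against $\mathcal P_0$ and the moments of its normal derivative against $\mathcal P_2$;
- in the element, the moments against $\mathcal P_1$.

Suppose that the degrees of freedom attached to a closed triangle $T$ vanish. Then all derivatives of order at most 2 vanish on $\partial T$. With $b_T$ the cubic bubble, the trace on $T$ lies in $b_T^3\mathcal P_0$ and the normal derivative lies in $b_T^2\mathcal P_2$, so both vanish. If all degrees of freedom vanish, the polynomial lies in $b_K^2\mathcal P_1$, with $b_K$ the quartic bubble, and is zero. The element is thus unisolvent and $C^1$ conforming.

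On each simplex $S$ containing $a$, give $\varphi_a$ the degrees of freedom of the constant function $1/(1+\dim S)$. Set all its other degrees of freedom to zero. Then $\sum_a\varphi_a=1$, and the stated vanishing property holds.

The monomial coefficients of $\varphi_a|_K$ are continuous semialgebraic functions of the vertices of the nondegenerate tetrahedron $K$. Regard them as functions on the closed semialgebraic set $\{(K,t):t|K|=1\}\subset\mathbb R^{13}$. A continuous semialgebraic function on a closed semialgebraic set has at most polynomial growth [6, Proposition 2.6.2]. Since $\Omega$ is bounded, the coefficients are at most $C|K|^{-s}$, which proves the bound. ∎
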